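# Decoding at the Gilbert–Varshamov bound and at capacity in the sum-rank and Hamming metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study long codes in the sum-rank metric with a fixed block shape. This includes binary codes in the Hamming metric. Over every finite field and at every rate, we construct codes that approach the Gilbert–Varshamov bound and can be decoded in polynomial time up to half their designed distance. For binary codes this was known only at low rates. Over every finite field, we also give explicit codes that can be list decoded up to capacity in subexponential time. In large characteristic we reach capacity in polynomial time for every block shape, including square blocks. All three results come from one soft-decision interpolation theorem for differential equations on algebraic curves.

## 1. Introduction

Fix $G=\mathbb F_q^{a\times b}$ with $a\le b$. For $X\in G$ put $\operatorname{wt}X=\operatorname{rk}(X)/a$, and extend wt additively to $G^\ell$. The normalized sum-rank distance between $x,y\in G^\ell$ is $\operatorname{wt}(x-y)\in[0,\ell]$. The case $a=b=1$ is the Hamming metric. A code $\mathcal C\subseteq G^\ell$ has rate $\ell^{-1}\log_{|G|}|\mathcal C|$.

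Let $\bar\rho$ be the mean weight of an element of $G$, and define
$$z(\lambda)=\sum_{X\in G}e^{-\lambda\operatorname{wt}X},\qquad h(\rho)=\min_{\lambda\ge0}\bigl(\ln z(\lambda)+\lambda\rho\bigr),\qquad C(\rho)=1-\frac{h(\rho)}{\ln|G|}.$$
For $0<\rho<\bar\rho$ the minimum is attained at some $\lambda>0$, and $C(\rho)>0$.

A ball of radius $\rho\ell$ has $e^{\ell h(\rho)+o(\ell)}$ points. Hence $C(\delta)$ is the *Gilbert–Varshamov (GV) rate* for distance $\delta\ell$, and $C(\rho)$ is the *list-decoding capacity* for radius $\rho\ell$. For binary Hamming codes, $C=1-H_2$. Random codes attain both bounds. The problem is to attain them with efficient decoders.

### 1.1 Previous results

**Sum-rank codes.** Linearized Reed–Solomon codes [2] and the Drinfeld-module codes of Giannoni, Micheli and Papikian [1] can be decoded up to relative radius $(1-R)/2$ at rate $R$. Their number of blocks is bounded by the field size. Long codes over fixed fields were constructed in [3]. For large blocks the capacity is $(1-\rho)(1-\rho a/b)$, attained by random codes [4]. The algebraic list decoders for the rank and sum-rank metrics [5–8] rely on rectangular blocks. To our knowledge, none approaches capacity for a fixed shape with $a\ge2$.

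**Decoding binary codes on the GV bound.** Thommesen [9] showed that random concatenated codes meet the GV bound. Guruswami and Indyk [10] decoded them up to half the distance at rates below about $10^{-4}$. This was raised to about $0.02$ in [11, 12]. Later work such as [13, 14] concerns rates tending to zero.

**List decoding binary codes.** The benchmark for polynomial-time list decoding is the Blokh–Zyablov rate, reached by Guruswami and Rudra [15]:
$$R_{BZ}(\rho)=1-H_2(\rho)-\rho\int_0^{1-H_2(\rho)}\frac{dx}{H_2^{-1}(1-x)}.$$
We know of no earlier binary codes, explicit or random, that can be list decoded up to capacity in time $2^{o(\ell)}$.

**Large alphabets.** Brakensiek, Chen, Putterman, Zhang and Zheng [16] recently list decoded Reed–Solomon codes over prime fields up to capacity in the Hamming metric, using "hidden derivatives". See also Jeronimo [17] and the exposition [18]. We build on their idea.

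### 1.2 New results

"Explicit" means constructible and encodable in deterministic polynomial time. Implied constants and exponents depend on the parameters fixed in each statement.

**Theorem A (the GV bound in polynomial time).** *Fix $G$, $0<\delta<\bar\rho$ and $\varepsilon>0$. The following hold for infinitely many $\ell$.*

1. *There is an explicit code in $G^\ell$ of rate at least $C(\delta)-\varepsilon$ that can be list decoded from radius $\delta\ell/2$ in deterministic polynomial time.*
2. *A randomized polynomial-time construction produces deterministic polynomial-time maps $E:\mathcal X\times\mathcal S\to G^\ell$ and $\operatorname{Dec}:G^\ell\to\mathcal X$, with $|\mathcal X|\ge|G|^{(C(\delta)-\varepsilon)\ell}$. With probability $1-2^{-\Omega(\ell)}$, the following hold for every message $x$ and all but a $2^{-\Omega(\ell)}$ fraction of the seeds $\sigma\in\mathcal S$:*
   - *$E(x,\sigma)$ has distance more than $\delta\ell$ from $E(x',\sigma')$ for all $(x',\sigma')\ne(x,\sigma)$;*
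   - *$\operatorname{Dec}(y)=x$ for every $y$ within distance $\delta\ell/2$ of $E(x,\sigma)$.*

The words $E(x,\sigma)$ with these properties form a code of rate at least $C(\delta)-\varepsilon$ and minimum distance more than $\delta\ell$. Its decoder corrects every error of weight at most $\delta\ell/2$. The seed need not be secret, and it is not given to the decoder.

For binary codes, part 1 gives rate $1-H_2(2\rho)$ at radius $\rho$. Numerically, this exceeds $R_{BZ}(\rho)$ for $\rho$ below about $0.12$.

| $\rho$ | 0.01 | 0.05 | 0.10 |
|---|---|---|---|
| Blokh–Zyablov [15] | 0.778 | 0.446 | 0.252 |
| Theorem A | 0.859 | 0.531 | 0.278 |

**Theorem B (capacity over every field).** *Fix $G$, $0<\rho<\bar\rho$ and $0<\varepsilon<C(\rho)$. Let $p$ be a sufficiently large prime, $s=\lceil\log_{|G|}p\rceil$ and $\ell=ps$. Let $\phi:\mathbb F_p\to G^s$ be any injection. The code*
$$\bigl\{(\phi(f(\alpha)))_{\alpha\in\mathbb F_p}:\ f\in\mathbb F_p[x],\ \deg f\le(C(\rho)-\varepsilon)p\bigr\}\subseteq G^\ell$$
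*has rate $C(\rho)-\varepsilon-o(1)$. It can be list decoded from radius $\rho\ell$ in deterministic time $2^{\ell^{1-\varepsilon}}$.*

For example, writing the symbols of a prime-field Reed–Solomon code in binary achieves the capacity $1-H_2(\rho)$ with subexponential lists. A random subcode has lists of size $O(1/\varepsilon)$ (Remark 5).

Let $C_\infty$ be the piecewise linear function that equals $(1-\rho)(1-\rho a/b)$ at $\rho=0,\frac1a,\dots,1$. We show in Section 6 that $C(\rho)\le C_\infty(\rho)+\ln4/(ab\ln q)$. So the next theorem attains capacity.

**Theorem C (capacity in polynomial time).** *Fix $a\le b$, $0<\rho<1$ and $0<\varepsilon<C_\infty(\rho)$. There are $\ell_0$ and $p_0$ such that explicit codes in $(\mathbb F_q^{a\times b})^\ell$ of rate at least $C_\infty(\rho)-\varepsilon$ can be list decoded deterministically from radius $\rho\ell$ in each of the following cases.*

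1. *$\ell\ge\ell_0$ and $\operatorname{char}\mathbb F_q\ge ab\ell$. The codes are $\mathbb F_q$-linear and the time is $q^{O(1)}$.*
2. *$q$ is a fixed square, $\operatorname{char}\mathbb F_q\ge p_0$, and $\ell$ ranges over an infinite set. The time is $\ell^{O(1)}$.*

For square blocks, the relative radius approaches at least $1-\sqrt R$, compared with $(1-R)/2$ in [1].

**Limitations.** The exponents in the running times are very large. The codes are nonlinear, except in Theorem C(1). We do not know how to recognize the exceptional seeds in Theorem A(2) efficiently. Polynomial-time decoding at capacity over small fields remains open, as does the case of one large square block.

### 1.3 Method and credit

Theorem 2 finds a differential equation satisfied by every function that is sufficiently likely under given local data. Interpolating with derivatives that the decoder never sees is the idea of [16]. For unweighted finite lists on the projective line, Theorem 2 gives essentially the trade-off in [17]. We add three things:

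- likelihood weights, converted into multiplicities in the spirit of Koetter and Vardy [19];
- local constraints of positive dimension, such as rank conditions;
- curves of any genus.

The proof is a short count of partitions. Its logarithmic gain is analogous to the one in Demailly's estimates for jet differentials [20].

In genus zero we solve the equation by Kopparty's method [21]. That method needs the characteristic to exceed the message degree, so it fails over a fixed field. Section 4 gives a replacement, using reduction at places of large degree as in [22] and evasive sets as in [23].

## 2. The interpolation theorem

### 2.1 Curves

Let $F$ be a function field of genus $g$ with finite constant field $\mathbb F$ and distinct rational places $P_\infty,P_1,\dots,P_n$. Write $\mathcal L(j)=\mathcal L(jP_\infty)$.

We fix a derivation $\partial$ of $F$. For $F=\mathbb F(x)$, take $\partial=d/dx$. For $g\ge1$, take a separating element $x$ and put $\partial=\theta\,d/dx$, where
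$$0\ne\theta\in\mathcal L\bigl((3g-1)P_\infty-(dx)\bigr).$$
This divisor has degree $g+1$, so $\theta$ exists. In both cases:

- at every place $P\ne P_\infty$ with local parameter $t$, we have $\partial=u\,d/dt$ with $u$ regular at $P$;
- $u(P)\ne0$ at all but at most $g+1$ of these places;
- $\partial\mathcal L(j)\subseteq\mathcal L(j+3g)$.

Call $P\ne P_\infty$ *ordinary* if $u(P)\ne0$.

Fix $N\ge1$ and a local parameter at each $P_i$. Let $J_i(f)\in\mathbb F^N$ consist of the first $N$ Taylor coefficients of $f$ at $P_i$. For $Q\in F[Y_0,Y_1,\dots]$, write $Q[f]=Q(f,\partial f,\partial^2f,\dots)$.

### 2.2 Local constraints

Let $0\le D\le N$ and $\Delta\ge1$. A *$(D,\Delta)$-system* in $\mathbb F^N$ assigns to each set of $D+1$ coordinates a nonzero polynomial of degree at most $\Delta$ in those coordinates. We use the same letter $Z$ for a system and its zero set, and put $D(Z)=D$. A point is given by a $(0,1)$-system. For $D=N$ the system is empty and $Z=\mathbb F^N$.

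Call a monomial *reduced* if at most $D$ of its $N$ exponents are at least $\Delta$.

**Lemma 1.** *Give the variables positive integer weights, and let $Z$ be a $(D,\Delta)$-system. There is a linear map sending each polynomial to a combination of reduced monomials that is congruent to it modulo the system and has no larger weighted degree. Moreover, $|Z|\le(2\Delta)^N|\mathbb F|^D$.*

*Proof.* Choose a monomial order refining weighted degree. A monomial with $D+1$ exponents at least $\Delta$ is divisible by the leading monomial of the corresponding polynomial. It is therefore congruent to a combination of smaller monomials. Fix one such rule for each non-reduced monomial and iterate.

For the last claim, also use the rules $X^{|\mathbb F|}\mapsto X$. At most $\binom ND\Delta^{N-D}|\mathbb F|^D$ monomials remain, and they span the functions on $Z$. ∎

A *soft input* consists of, for each $i\le n$, a finite family $\mathcal Z_i$ of systems with degree bound $\Delta$, and numbers $\omega_i(Z)>0$ with $\sum_{Z\in\mathcal Z_i}\omega_i(Z)\le1$. For $B\ge1$ define
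$$\operatorname{cost}_B(f)=\sum_{i=1}^n\ \min_{Z\in\mathcal Z_i,\ J_i(f)\in Z}\Bigl(D(Z)\ln B+\ln\frac1{\omega_i(Z)}\Bigr).$$
An empty minimum is $+\infty$. If all the $Z$ are points, the cost is a negative log-likelihood and does not depend on $B$.

**Theorem 2.** *There is an integer $c_0=c_0(N,\Delta)$ with the following property. Let $B\ge1$ and $0\le k\le Nn$ be integers, and put $L=\lceil B\ln(4B)\rceil$. For every soft input there is a nonzero $Q\in F[Y_0,\dots,Y_{L-1}]$, of total degree at most $L$ and with coefficients in $\mathcal L(c_0Bn+g)$, such that $Q[f]=0$ for every $f\in\mathcal L(k)$ satisfying*
$$\operatorname{cost}_B(f)\le(Nn-k)\ln B-c_0n-22Bg.\tag{1}$$

*Proof.* **Step 1: counting monomials.** Take variables $X_0,X_1,\dots$ and $Y_0,Y_1,\dots$, and give $X_j$ and $Y_j$ weight $j+1$. Let $M(v)$ be the number of monomials in the $X_j$ of weighted degree at most $v$. This is the number of partitions of size at most $v$. For $\beta>0$,
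$$M(v)\le e^{\beta v}\prod_{j\ge1}(1-e^{-\beta j})^{-1}\le\exp\Bigl(\beta v+\frac{\pi^2}{6\beta}\Bigr).$$
Taking $\beta=1/(2B)$ gives $M(v)e^{-v/B}<1=M(0)$ for $v\ge7B^2$. So $M(v)e^{-v/B}$ attains its maximum at an integer $w$ with $0\le w<7B^2$. Writing $M=M(w)$, we get
$$M(w+j)\le e^{j/B}M\qquad\text{for all }j\in\mathbb Z.\tag{2}$$

The number of partitions of size at most $w$ with a part larger than $L$ is at most
$$\sum_{j>L}M(w-j)\le MBe^{-L/B}\le M/4.$$
By conjugation of partitions, the same bound holds for those with more than $L$ parts.

Let $\mathcal W$ be the set of monomials in $Y_0,\dots,Y_{L-1}$ of weighted degree at most $w$ and total degree at most $L$. Then
$$M/2\le|\mathcal W|\le4^L.\tag{3}$$

For $I\subseteq\{0,\dots,N-1\}$, let $M_I(v)$ count the monomials of weighted degree at most $v$ that involve no $X_j$ with $j\in I$. Multiply these by all monomials in $(X_j)_{j\in I}$ with exponents below $B$. The products are distinct, so $B^{|I|}M_I(v)\le M(v+N^2B)$. By (2),
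$$\sum_{0\le\nu<\mu}M_I(w+\nu)\le e^{N^2}B^{1-|I|}e^{\mu/B}M.\tag{4}$$

**Step 2: the conditions for one constraint.** Put $K=\lceil(2\Delta)^Ne^{N^2}\rceil$. Let $V$ be the space of combinations of the monomials in $\mathcal W$ with coefficients in $\mathcal L(2KBn+g)$. By Riemann's inequality and (3),
$$\dim_{\mathbb F}V>KBMn.\tag{5}$$

Fix $i$, with local parameter $t$. Say that a series $\sum_\nu c_\nu t^\nu$ with $c_\nu\in\mathbb F[X_0,X_1,\dots]$ has *level $v$* if every $c_\nu$ has weighted degree at most $v+\nu$. Elements of $\mathbb F[[t]]$ have level 0. Levels add under multiplication, and $d/dt$ raises the level by one. Hence so does $\partial$.

The universal series $\mathbf f=\sum_jX_jt^j$ has level 1, so $\partial^j\mathbf f$ has level $j+1$. For $Q\in V$, the series $Q[\mathbf f]=\sum_\nu c_\nu t^\nu$ therefore has level $w$. Each $c_\nu$ depends linearly on $Q$.

Fix $Z\in\mathcal Z_i$, put $D=D(Z)$, and let $\mu\ge1$. Apply Lemma 1 in the variables $X_0,\dots,X_{N-1}$, and require $c_0,\dots,c_{\mu-1}$ to reduce to zero. These linear conditions on $Q$ imply that $Q[f]$ vanishes to order at least $\mu$ at $P_i$ whenever $J_i(f)\in Z$.

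A reduced monomial has exponents below $\Delta$ on some set $I\subseteq\{0,\dots,N-1\}$ of size $N-D$. There are at most $(2\Delta)^N$ choices for $I$ and those exponents. By (4), the number of conditions is at most
$$KB^{1-N+D}e^{\mu/B}M.\tag{6}$$

**Step 3: multiplicities.** Impose these conditions for every $i$ and every $Z\in\mathcal Z_i$, with
$$\mu_i(Z)=\bigl\lfloor B\bigl((N-D(Z))\ln B+\ln\omega_i(Z)\bigr)\bigr\rfloor.$$
Impose nothing if $\mu_i(Z)\le0$. By (6), the pair $(i,Z)$ contributes at most $KBM\omega_i(Z)$ conditions. The total is at most $KBMn$. By (5), some nonzero $Q\in V$ satisfies them all.

**Step 4: zeros and poles.** Put $c_0=2K+3N+3$, and let $f\in\mathcal L(k)$ satisfy (1). The function $Q[f]$ has no pole outside $P_\infty$. Since $L\le B\ln B+3B$ and $w<7B^2$, its pole order is at most
$$2KBn+g+Lk+3gw\le B\bigl(k\ln B+(2K+3N)n+22Bg\bigr).$$
Its number of zeros, counted with multiplicity, is at least
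$$B\bigl(Nn\ln B-\operatorname{cost}_B(f)\bigr)-n\ge B\bigl(k\ln B+c_0n+22Bg\bigr)-n.$$
The second bound exceeds the first by at least $2n$. Hence $Q[f]=0$. ∎

**Computing $Q$.** The slack in Step 4 allows each $\mu_i(Z)$ to be lowered by one, so the logarithms need only be approximated. We have $\mu_i(Z)\le NB\ln B$. By (2) and (3), each $c_\nu$ that is used has at most $2B^N4^L$ monomials. Given a basis of the coefficient space and its local expansions, $Q$ is thus found by linear algebra in time polynomial in $4^L$, $n$, $g$, $\log|\mathbb F|$ and the input size.

## 3. Genus zero and the proof of Theorem B

We use the usual reduction to nonsingular solutions.

**Lemma 3.** *Let $Q\ne0$ have total degree at most $L<\operatorname{char}\mathbb F$. One can compute at most $L$ pairs $(T,S)$ of iterated partial derivatives of $Q$ with the following properties. In each pair, $S$ is the partial derivative of $T$ with respect to the last variable $Y_d$ occurring in $T$. Every solution of $Q[f]=0$ satisfies $T[f]=0\ne S[f]$ for some pair.*

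*Proof.* Starting from $Q$, repeatedly differentiate with respect to the last variable that occurs. No derivative is the zero polynomial, because all exponents are below the characteristic. After at most $L$ steps we reach a nonzero element of $F$. Let $S$ be the first polynomial in this sequence with $S[f]\ne0$, and let $T$ be its predecessor. ∎

**Proposition 4.** *In Theorem 2, suppose that $F=\mathbb F(x)$ and $\operatorname{char}\mathbb F>\max(k,L)$. All polynomials $f$ of degree at most $k$ with*
$$\operatorname{cost}_B(f)\le(Nn-k)\ln B-c_0n$$
*can be listed in deterministic time $|\mathbb F|^{O(L)}$ times a polynomial in the input size.*

*Proof.* We follow [21]. Compute $Q$. Given a solution $f$, choose $(T,S)$ and $d<L$ as in Lemma 3. The nonzero polynomial $S[f]$ has degree at most $c_0Bn+Lk=|\mathbb F|^{O(1)}$. So $S[f](\alpha)\ne0$ for some $\alpha$ in a fixed extension field of size $|\mathbb F|^{O(1)}$.

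Write $f=\sum f_j(x-\alpha)^j$. For $\nu\ge1$, the coefficient of $(x-\alpha)^\nu$ in $T[f]$ is
$$S[f](\alpha)\,\frac{(d+\nu)!}{\nu!}\,f_{d+\nu}+(\text{a polynomial in }f_0,\dots,f_{d+\nu-1}).$$
The factor multiplying $f_{d+\nu}$ depends only on $f_0,\dots,f_d$, and it is nonzero when $d+\nu\le k$. Hence $f_0,\dots,f_d$ determine $f$ recursively.

Try all $|\mathbb F|^{O(L)}$ choices of the pair, of $\alpha$ and of $f_0,\dots,f_d$. Keep the resulting polynomials that lie in $\mathbb F[x]$ and meet the cost bound. ∎

**Proof of Theorem B.** The rate claim follows from $s\ln|G|=\ln p+O(1)$.

Write $C=C(\rho)$, and let $\lambda$ attain $h(\rho)$. Take $N=\Delta=1$, $n=p$ and $k=\lfloor(C-\varepsilon)p\rfloor$. Given a received word $(y_i)\in(G^s)^p$, let $\mathcal Z_i$ consist of the points $v\in\mathbb F_p$, with
$$\omega_i(v)=z(\lambda)^{-s}e^{-\lambda\operatorname{wt}(y_i-\phi(v))}.$$
These numbers sum to at most 1 because $\phi$ is injective. A codeword within distance $\rho\ell$ has cost at most
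$$\ell\bigl(\ln z(\lambda)+\lambda\rho\bigr)=(1-C)\,p\ln p+O(p).$$

We have $(1-C+\varepsilon)(1-\varepsilon)=1-C+\varepsilon(C-\varepsilon)>1-C$. So we can choose $\varepsilon'>\varepsilon$ with $(1-C+\varepsilon)(1-\varepsilon')>1-C$. Put $B=\lceil p^{1-\varepsilon'}\rceil$.

For large $p$ we have $L<p$, and the cost above is at most $(p-k)\ln B-c_0p$. Proposition 4 finds all such codewords in time
$$\exp\bigl(O(p^{1-\varepsilon'}\ln^2p)\bigr)\le2^{\ell^{1-\varepsilon}}.\qquad∎$$

**Remark 5 (constant lists).** Split the message space as $\mathcal X\times\mathcal S$, with $|\mathcal S|=|G|^{(\varepsilon+o(1))\ell}$. Keep only the messages $(x,\psi(x))$, where $\psi$ is a random $\tau$-wise independent function. This loses $\varepsilon+o(1)$ in rate. Each ball of radius $\rho\ell$ contains $e^{o(\ell)}$ original codewords. So some ball retains $\tau$ of them with probability at most $|G|^\ell(e^{o(\ell)}/|\mathcal S|)^\tau$. This is exponentially small for $\tau=\lceil2/\varepsilon\rceil$.

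## 4. Soft decoding over a fixed field

Let $\mathbb F$ be a fixed field of square order and characteristic $p$. We use three standard facts.

- For infinitely many $n$, the Garcia–Stichtenoth tower [24] contains a function field over $\mathbb F$ with rational places $P_\infty,P_1,\dots,P_n$ and genus $g\le n/(\sqrt{|\mathbb F|}-1)\le n/(p-1)$.
- In this tower one can compute, in deterministic time polynomial in $n$, Riemann–Roch spaces of divisors of polynomial size, all places whose residue field has polynomial size, and local expansions to polynomial precision [25, 26].
- The number of places of degree $m$ is at least $(|\mathbb F|^m-(2+7g)|\mathbb F|^{m/2})/m$ [27, Corollary 5.2.10].

**Theorem 6.** *Fix $N$, $\Delta$ and $\eta>0$. There is $p_0$ such that the following holds for every fixed $\mathbb F$ of square order and characteristic $p\ge p_0$, and every fixed $R\in(\eta,1-\eta)$.*

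*For all large $n$ as above, with $k=\lfloor RNn\rfloor$, there is an explicit injection $\operatorname{Enc}:\mathcal M\to\mathcal L(k)$. Here $\mathcal M$ is a vector space over a prime field, and $|\mathcal M|\ge|\mathbb F|^{(R-\eta)Nn}$. Given a soft input, all $v\in\mathcal M$ with*
$$\operatorname{cost}_p(\operatorname{Enc}v)\le(1-R-\eta)Nn\ln p\tag{7}$$
*can be listed in deterministic time polynomial in $n$ and the input size.*

*Proof.* Put $B=\lfloor p/\ln^2p\rfloor$. Then $Bg\le n$. As $p\to\infty$, we have $\ln B=(1-o(1))\ln p$ and $L=o(p)$. Also $\operatorname{cost}_B\le\operatorname{cost}_p$. So (7) implies (1) when $p_0$ is large.

Theorem 2 now gives, in polynomial time, an equation $Q[f]=0$ satisfied by all the required functions. We design Enc so that every such equation can be solved on its image. Below, "constant" means independent of $n$ and $Q$.

**Step 1: auxiliary places.** Let $m$ be least with $|\mathbb F|^m\ge n^3$, and let $\mathbb K$ be the extension of $\mathbb F$ of degree $m$. Then $|\mathbb K|=O(n^3)$. Put
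$$n'=\Bigl\lfloor\frac{k-2g}{pm}\Bigr\rfloor=\Theta(n/\log n).$$
Choose distinct ordinary places $\mathfrak P_1,\dots,\mathfrak P_{n'}$ of degree $m$. There are enough of them by the third fact above. Identify their residue fields with $\mathbb K$, and set
$$\Lambda_j(f)=\bigl((\partial^if)(\mathfrak P_j)\bigr)_{0\le i<p}\in\mathbb K^p.$$

If $f$ vanishes to order at least $p$ at $\mathfrak P_j$, then $\Lambda_j(f)=0$. If it vanishes to order exactly $i<p$, then $(\partial^if)(\mathfrak P_j)\ne0$, because the place is ordinary and $i!\ne0$. So $\Lambda_j$ induces a bijection $\mathcal O_{\mathfrak P_j}/\mathfrak P_j^p\to\mathbb K^p$.

Since $k-pmn'\ge2g$, Riemann–Roch shows that the $\mathbb F$-linear map
$$(\Lambda_j)_j:\mathcal L(k)\longrightarrow(\mathbb K^p)^{n'}\tag{8}$$
is onto. Fix a linear right inverse.

**Step 2: solutions lie on small varieties.** We claim that there is a constant $\Delta'$ with the following property. From $Q$ and $j$ one can compute, in polynomial time, at most $L$ systems in $\mathbb K^p$, each an $(L,\Delta')$-system, whose zero sets together contain $\Lambda_j(f)$ for every solution $f\in\mathcal L(k)$.

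Fix a pair $(T,S)$ from Lemma 3, with last variable $Y_d$, where $d<L$. Suppose $T[f]=0\ne S[f]$. Differentiating gives
$$\partial^{d+1}f=-\frac{T^*[f]}{S[f]},\qquad T^*=T^\partial+\sum_{i<d}Y_{i+1}T_{Y_i}.$$
Here $T^\partial$ is obtained by applying $\partial$ to the coefficients, and $T_{Y_i}$ is a partial derivative.

Differentiate repeatedly, substituting this expression for $\partial^{d+1}f$ each time. Each step raises the power of $S$ in the denominator by at most two. Hence
$$\partial^if=A_i[f]\big/S[f]^{2p}\qquad(0\le i<p).$$
The polynomials $A_i\in F[Y_0,\dots,Y_d]$ do not depend on $f$. They and $S^{2p}$ have degree at most a constant $\kappa$, and their coefficients lie in $\mathcal L(O(n))$.

For each $I\subseteq\{0,\dots,p-1\}$ of size $L+1$, we seek a nonzero polynomial $E_I$ over $F$, of degree at most $\Delta'$, such that
$$S^{2p\Delta'}E_I\bigl((A_i/S^{2p})_{i\in I}\bigr)=0\quad\text{in }F[Y_0,\dots,Y_d].$$
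This is a homogeneous linear system with $\binom{\Delta'+L+1}{L+1}$ unknowns and at most $(\kappa\Delta'+1)^L$ equations. It has a nonzero solution once the constant $\Delta'$ is large enough. The system has constant size, so Cramer's rule gives a solution with entries in $\mathcal L(O(n))$ in polynomial time. By construction, $E_I((\partial^if)_{i\in I})=0$.

Multiply $E_I$ by a power of a local parameter at $\mathfrak P_j$ so that the least valuation of its coefficients is zero. Its reduction is a nonzero polynomial over $\mathbb K$. Every $\partial^if$ is regular at $\mathfrak P_j$, so this reduction vanishes at $\Lambda_j(f)$. As $I$ varies, the reductions form an $(L,\Delta')$-system. This proves the claim. Note that $S[f]$ is allowed to vanish at $\mathfrak P_j$.

**Step 3: an evasive set.** Let $\mathcal U$ be the family of zero sets of all $(L,\Delta')$-systems in $\mathbb K^p$. Counting coefficients and using Lemma 1 gives a constant $c_1$ such that
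$$|\mathcal U|\le|\mathbb K|^{c_1},\qquad|U|\le c_1|\mathbb K|^L\quad(U\in\mathcal U).$$
Choose a prime $p'$ with $|\mathbb K|^{p-L-2}\le p'\le2|\mathbb K|^{p-L-2}$. We construct a set $W\subseteq\mathbb K^p$ with
$$|W|=p',\qquad|W\cap U|\le c_1+1\quad(U\in\mathcal U).\tag{9}$$

Start from the empty set. Repeatedly add the new point that minimizes
$$\Phi(W)=\sum_{U\in\mathcal U}|\mathbb K|^{|W\cap U|}.$$
At least half of $\mathbb K^p$ is always unused. So a uniformly random unused point lies in a given $U$ with probability at most $2c_1|\mathbb K|^{L-p}$. The best point therefore multiplies $\Phi$ by at most $1+2c_1|\mathbb K|^{L-p+1}$. After $p'$ steps,
$$\Phi\le|\mathbb K|^{c_1}e^{4c_1/|\mathbb K|}\le|\mathbb K|^{c_1+1},$$
which gives (9). All the sets involved have polynomial size, so this takes polynomial time. Fix a bijection $\iota:\mathbb F_{p'}\to W$.

**Step 4: encoding.** Let $\mathcal M$ be the space of polynomials over $\mathbb F_{p'}$ of degree at most $(1-\eta/2)n'$. Note that $p'>n'$. Define $\operatorname{Enc}v$ by applying the right inverse of (8) to
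$$\bigl(\iota(v(1)),\dots,\iota(v(n'))\bigr).$$
This map is injective. For large $p_0$ and $n$,
$$\log_{|\mathbb F|}|\mathcal M|\ge\Bigl(1-\frac\eta2\Bigr)\Bigl(1-\frac{L+2}p\Bigr)(k-2g-pm)\ge(R-\eta)Nn.$$

**Step 5: decoding.** Compute $Q$ and the systems of Step 2, and intersect their zero sets with $W$. By (9), this gives for each $j$ a list of at most $L(c_1+1)$ elements of $\mathbb F_{p'}$. The list contains $v(j)$ for every $v$ satisfying (7).

Apply Proposition 4 over $\mathbb F_{p'}$, with $N=\Delta=1$ and uniform weights on these lists. Use a constant parameter $B'$ such that
$$(\eta/2)\ln B'\ge c_0(1,1)+\ln\bigl(L(c_1+1)\bigr).$$
This finds every $v\in\mathcal M$ consistent with all the lists, in time $(p')^{O(1)}=n^{O(1)}$. Finally, discard those that violate (7). ∎

## 5. Proof of Theorem A

For $\mathbb F=\mathbb F_{p^2}$, the budget in (7) is proportional to $\ln p=\frac12\ln|\mathbb F|$. This factor $\frac12$ is exactly what decoding up to half the GV distance requires.

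**Parameters.** Let $\lambda>0$ attain $h(\delta)$, and put $r=\ln|G|-\ln z(\lambda)$. Then
$$r-\lambda\delta=C(\delta)\ln|G|>0.$$
Choose $\eta>0$ small and then a large prime $p$. Put
$$R=1-\frac{\lambda\delta}r-2\eta,\qquad s=\Bigl\lceil\frac{2\ln p}r\Bigr\rceil,\qquad\Gamma=s\ln|G|+2.$$
Since $\Gamma=O(\ln p)$, for large $p$ we have
$$\frac{\lambda\delta s}2+\ln\Gamma\le(1-R-\eta)\ln p,\qquad1+2\Gamma\le p^\eta.\tag{10}$$
Apply Theorem 6 with $\mathbb F=\mathbb F_{p^2}$ and $N=\Delta=1$. Set $\ell=ns$.

**The inner code.** We claim that there is an injection $\phi:\mathbb F\to G^s$ with
$$\sum_{\xi\in\mathbb F}e^{-\lambda\operatorname{wt}(y-\phi(\xi))}\le\Gamma\qquad\text{for all }y\in G^s.\tag{11}$$
Injections exist because $|G|^s\ge e^{rs}\ge p^2$. Choose one uniformly at random, fix $y$, and call the sum $\Sigma$. Each term lies in $[0,1]$ and has mean $e^{-rs}\le p^{-2}$.

For independent samples, the inequality $e^x\le1+(e-1)x$ on $[0,1]$ gives $\mathbb Ee^\Sigma\le e^{e-1}$. Sampling without replacement does not increase the expectation of a convex function of the sum [28, Theorem 4]. Hence
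$$\Pr[\Sigma>\Gamma]\le e^{e-3}|G|^{-s}<|G|^{-s}.$$
A union bound over $y$ proves the claim. The map $\phi$ has constant size and is found by exhaustive search.

Let $\phi_1,\dots,\phi_n$ be obtained by composing $\phi$ with permutations of $\mathbb F$. Each satisfies (11). For $v\in\mathcal M$ and $f=\operatorname{Enc}v$, define
$$c(v)=\bigl(\phi_1(f(P_1)),\dots,\phi_n(f(P_n))\bigr)\in G^\ell.$$
The map $c$ is injective because $k<n$. Its rate is at least
$$\frac{(R-\eta)\,2\ln p}{s\ln|G|}\ \longrightarrow\ \frac{r-\lambda\delta-3\eta r}{\ln|G|}\ge C(\delta)-3\eta\qquad(p\to\infty).$$
We may therefore assume that the rate is at least $C(\delta)-4\eta$.

**Proof of part 1.** Given $(y_i)\in(G^s)^n$, use the points $\xi\in\mathbb F$ as local constraints, with
$$\omega_i(\xi)=\Gamma^{-1}e^{-\lambda\operatorname{wt}(y_i-\phi_i(\xi))}.$$
By (11) this is a soft input. If $c(v)$ is within distance $\delta\ell/2$ of the received word, then $\operatorname{Enc}v$ has cost at most $n(\lambda\delta s/2+\ln\Gamma)$. By (10), Theorem 6 finds $v$. We then discard the codewords outside the ball.

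This works for every choice of the permutations. The identity permutations give an explicit code.

**Proof of part 2.** Following Thommesen's idea [9], choose the permutations independently and uniformly. For $\xi\ne\xi'$, conditioning on $\phi_i(\xi)$ and using (11) gives
$$\mathbb E\,e^{-\lambda\operatorname{wt}(\phi_i(\xi)-\phi_i(\xi'))}\le\frac\Gamma{p^2-1}\le\frac{2\Gamma}{p^2}.$$

Call $v$ *bad* if some other $c(v')$ lies within distance $\delta\ell$ of $c(v)$. Fix $v$ and put $f=\operatorname{Enc}v$. Consider the functions $f'\ne f$ in $\mathcal L(k)$ that differ from $f$ at exactly $j$ of the $P_i$. There are none if $j<n-k$. Otherwise there are at most $\binom njp^{2(k-n+j+1)}$, since a divisor of degree $d\ge0$ has Riemann–Roch dimension at most $d+1$.

Markov's inequality, a union bound and (10) give
$$\begin{aligned}\Pr[v\text{ is bad}]&\le e^{\lambda\delta\ell}\sum_j\binom njp^{2(k-n+j+1)}\Bigl(\frac{2\Gamma}{p^2}\Bigr)^j\\&\le p^{2(1-R-\eta)n}\,p^{2(k-n+1)}(1+2\Gamma)^n\ \le\ p^{2-\eta n}.\end{aligned}$$
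Put $\beta=p^{1-\eta n/2}$. With probability at least $1-\beta$, at most a $\beta$ fraction of $\mathcal M$ is bad. Assume this from now on.

It remains to spread the bad elements evenly over the messages. Split the vector space $\mathcal M$ as $\mathcal X\times\mathcal S$, where $\dim\mathcal S=\lceil\eta\dim\mathcal M\rceil$. For small $\eta$ we have $|\mathcal X|\ge|G|^{(C(\delta)-\varepsilon)\ell}$.

Let $\psi:\mathcal S\to\mathcal X$ be a $\tau$-wise independent function with uniform values. For example, evaluate a random polynomial of degree below $\tau$ over the field of order $|\mathcal M|$ and project to $\mathcal X$. Define
$$E(x,\sigma)=c\bigl(x+\psi(\sigma),\sigma\bigr).$$

Fix $x$, and let $b_x$ be the number of seeds $\sigma$ for which $(x+\psi(\sigma),\sigma)$ is bad. It is a sum of $\tau$-wise independent indicators, with mean at most $\beta|\mathcal S|$. Hence
$$\mathbb E\bigl[b_x(b_x-1)\cdots(b_x-\tau+1)\bigr]\le(\beta|\mathcal S|)^\tau,$$
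and so
$$\Pr\bigl[b_x\ge\tau+\sqrt\beta\,|\mathcal S|\bigr]\le\beta^{\tau/2}.$$
For a large constant $\tau$, we have $|\mathcal X|\beta^{\tau/2}=2^{-\Omega(\ell)}$. Thus, with probability $1-2^{-\Omega(\ell)}$, every $x$ has at most a $\sqrt\beta+\tau/|\mathcal S|=2^{-\Omega(\ell)}$ fraction of bad seeds.

If the seed is not bad, then $E(x,\sigma)$ has distance more than $\delta\ell$ from all other codewords. For any $y$ within distance $\delta\ell/2$ of it, the decoder of part 1 therefore returns the single element $(x+\psi(\sigma),\sigma)$. This determines $x$. ∎

## 6. Proof of Theorem C

Put $N=ab$, identify $G$ with $\mathbb F_q^N$, and let $D(j)=j(a+b-j)$. Then
$$D(j)=N\bigl(1-C_\infty(j/a)\bigr)\qquad(0\le j\le a).$$

**Comparison with capacity.** The number of matrices of rank $j$ is
$$\binom aj_q\prod_{i<j}(q^b-q^i)\ge q^{D(j)}/4.$$
So for every $\lambda\ge0$ and every $j$,
$$\ln z(\lambda)+\lambda\rho\ge D(j)\ln q-\ln4+\lambda(\rho-j/a).$$
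Average this over two consecutive integers $j$, with weights giving mean $\rho a$. The last term cancels, and we obtain $C(\rho)\le C_\infty(\rho)+\ln4/(N\ln q)$.

**Rank conditions are systems.** Over $\mathbb Q$, the variety of $a\times b$ matrices of rank at most $j$ has dimension $D(j)$. So any $D(j)+1$ entries satisfy a nonzero polynomial relation on it. Scale the relation to have coprime integer coefficients.

The relation vanishes identically on the product of a generic $a\times j$ matrix and a generic $j\times b$ matrix. It therefore remains valid, and nonzero, over every field. Thus every translate of $\{X:\operatorname{rk}X\le j\}$ lies in the zero set of a computable $(D(j),\Delta)$-system, where $\Delta$ depends only on $a$ and $b$.

**The soft input.** Take $\mathbb F=\mathbb F_q$ and $n=\ell$. Encode $f\in\mathcal L(k)$ as
$$(J_1(f),\dots,J_\ell(f))\in G^\ell.$$
This is injective when $k<N\ell$.

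Given a received word $(y_i)$, let $\mathcal Z_i$ consist of the systems for $y_i+\{X:\operatorname{rk}X\le j\}$, for $0\le j\le a$. Give each the weight $1/(a+1)$. The function $1-C_\infty$ is increasing and concave. By Jensen's inequality, every $f$ whose codeword is within distance $\rho\ell$ satisfies
$$\operatorname{cost}_B(f)\le N\ell\bigl(1-C_\infty(\rho)\bigr)\ln B+\ell\ln(a+1)\qquad\text{for all }B\ge1.\tag{12}$$

**Part 1.** Take $F=\mathbb F_q(x)$ and all polynomials of degree at most $k=\lfloor(C_\infty(\rho)-\varepsilon)N\ell\rfloor$. Choose a constant $B$ with
$$\varepsilon N\ln B\ge c_0+\ln(a+1).$$
For large $\ell$, the characteristic exceeds both $k$ and $L$. By (12), Proposition 4 finds all nearby codewords in time $q^{O(1)}$.

**Part 2.** Apply Theorem 6 with $\eta=\varepsilon/3$ and $R=C_\infty(\rho)-2\eta$, and encode only the functions in the image of Enc. The rate is at least $C_\infty(\rho)-\varepsilon$. Increase $p_0$ so that $\eta N\ln p_0\ge\ln(a+1)$. Then (12) with $B=p$ implies (7), so all nearby codewords are found in time $\ell^{O(1)}$. ∎
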